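\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathscr D}
\newcommand{\W}{\mathsf W}
\newcommand{\V}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Metastability of 3D Ising/Potts Models at Fixed Temperature]{Free Energy Landscape and Metastability of Three-dimensional Stochastic Ising and Potts Models at Fixed Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Glauber dynamics of the Ising and Potts models without external field on the three-dimensional torus of side $N$, at a low temperature that is kept fixed as $N\to\infty$. Sharp results on the metastability of these models have so far required the temperature to vanish. We prove that the mean transition time between pure phases, the inverse spectral gap and the mixing time all equal
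\[
N^{2}\exp(2\alpha_2N^2+2\alpha_1N)
\]
up to factors bounded uniformly in $N$. Here $\alpha_2$ is the surface tension and $\alpha_1$ is the step free energy. We also obtain the exponential law of the transition time, a Markov chain model reduction, and a description of the gateway configurations through which the transition passes.
\end{abstract}
\maketitle

\section{Introduction}

A Markov process is metastable when it has several almost stationary regimes and moves between them far more slowly than it relaxes inside each one. For a lattice spin system these regimes are the pure phases, and the basic problem is to compute the transition time from equilibrium quantities. The monographs \cite{BdH,OV} survey the subject. This article concerns the Ising and Potts models without external field in three dimensions.

\subsubsection*{Models in the zero-temperature limit}
When the box is fixed and the inverse temperature $\beta$ diverges, the problem reduces to the study of a finite energy landscape. With an external field this was carried out in \cite{NS,BAC,BM}. Without a field, Nardi and Zocca \cite{NZ} found the energy barrier in two dimensions, and Kim and Seo proved the Eyring--Kramers law in two \cite{KS2} and three \cite{KS3} dimensions. On the three-dimensional torus of side $N$, the result of \cite{KS3} says that the mean transition time is asymptotic to a constant times
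\begin{equation}\label{e_KS}
e^{\beta(2N^2+2N+2)}\qquad\text{as }\beta\to\infty .
\end{equation}
In two dimensions, Kim and Seo \cite{KSL} also allowed the box to grow, provided that $N^3\ll e^\beta$. In all these regimes the Gibbs measure concentrates on the monochromatic configurations.

\subsubsection*{Models at fixed temperature}
Phase coexistence in the thermodynamic sense corresponds to the opposite limit, where $\beta$ is fixed and $N\to\infty$. A typical configuration then has energy of order $N^3$, and the energy barrier no longer governs the transition. In three dimensions, the bounds in the literature are, to our knowledge, of the form $e^{cN^2}\le\mathrm{gap}^{-1}\le e^{CN^2}$; see \cite{Tho,Sch,BCT}. For the planar Ising model with free boundary conditions, the exponential rate is known to be the surface tension \cite{Mar,CGMS}. The analysis of a small external field in \cite{SS} has the same logarithmic precision. Relaxation inside one phase is much faster \cite{GS,GG}.

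\subsubsection*{Main achievement}
\emph{We determine the transition time at every fixed low temperature up to a constant factor.} It is of order
\begin{equation}\label{e_main}
N^2\exp(2\alpha_2N^2+2\alpha_1N),
\end{equation}
and so are the inverse spectral gap and the mixing time. Each factor reflects one part of the mechanism. A slab of the new phase is bounded by two rigid interfaces, which cost $2\alpha_2N^2$. The slab thickens one layer at a time, and a half-built layer is bounded by two steps, which cost $2\alpha_1N$. The steps are rough curves. Their fluctuations and their diffusion across the layer produce the factor $N^2$, which takes the place of the factor $e^{2\beta}$ in \eqref{e_KS}.

\subsubsection*{Averaging method}
The equilibrium part of the proof consists of three nested cluster expansions, for the bulk, the interface and the step. It reworks ideas of Dobrushin \cite{Dob}, Gallavotti \cite{Gal}, Bricmont, El Mellouki and Fr\"ohlich \cite{BEF}, and Miracle-Sol\'e \cite{MS}.

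The main difficulty is dynamical. A moving step meets thermal excitations of unbounded size, and we must show that they slow it down by a bounded factor only. In the language of Spohn \cite{Spo}, its mobility has to be positive. We average a test function first over the bulk excitations and then over those of the interface, and we show that each averaging costs a constant factor in the Dirichlet form. The reason is that erasing an excitation is exponentially cheaper than the inverse of its probability. These inequalities resemble the sweeping-out relations of Stroock and Zegarlinski \cite{SZ}. A projection onto the planar interface, with a polynomial loss, is used by Ganguly and Gheissari \cite{GG}. After the averaging, explicit paths suffice. Their order (site by site, row by row, layer by layer) is that of the canonical paths of \cite{KS3}, but the steps have random shapes.

\section{Main Results}

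\subsection{Models}
Let $\T_N=\Z/N\Z$ and $\Lambda=\T_N^3$. Fix $q\ge2$ and let $\mathcal X=\Z_q^\Lambda$, where the elements of $\Z_q=\Z/q\Z$ are called colors. An edge is \emph{bichromatic} if its endpoints have different colors, and $H(\sigma)$ is the number of such edges. The Gibbs measure is $\mu(\sigma)\propto e^{-\beta H(\sigma)}$. We write $\sigma\sim\zeta$ if the two configurations differ at exactly one site. The Metropolis dynamics $(\sigma(t))_{t\ge0}$ jumps from $\sigma$ to each $\zeta\sim\sigma$ at rate $e^{-\beta[H(\zeta)-H(\sigma)]_+}$. Let $\lambda_N$ be its spectral gap and $t_N^{\rm mix}$ its total variation mixing time at level $1/4$.

The metastable valleys are
\[
\V_a=\{\sigma:\text{at least }\tfrac23N^3\text{ sites have color }a\},\qquad a\in\Z_q .
\]
Put $\breve\V_a=\bigcup_{b\ne a}\V_b$ and $\mu_a=\mu(\,\cdot\mid\V_a)$. The \emph{transition time} $\tau_a$ is the hitting time of $\breve\V_a$.

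\begin{notation}
The letters $C,c$ denote positive constants depending only on $q$. We take $\beta$ large in terms of these constants, and $N$ large in terms of $\beta$. We write $A\lesssim B$ if $A/B$ is bounded by a constant depending only on $q$ and $\beta$, and $A\asymp B$ if also $B\lesssim A$. Limits and $o(1)$ refer to $N\to\infty$. Distances $d(\cdot,\cdot)$ are in the supremum norm, and a set is connected if it is so under steps of length one in that norm. Throughout,
\[
L=\log N,\qquad \ell=\lfloor L^2\rfloor .
\]
\end{notation}

\subsection{Main results: Eyring--Kramers law up to constants}
The surface tension $\alpha_2$ is the free energy per unit area of a horizontal interface. The step free energy $\alpha_1$ is the free energy per unit length of a step of height one on that interface. They depend only on $q$ and $\beta$ and are defined by the convergent series \eqref{e_a2} and \eqref{e_a1}. Both equal $\beta+O(e^{-c\beta})$. Set
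\[
\Gamma_N=2\alpha_2N^2+2\alpha_1N,\qquad \theta_N=N^2e^{\Gamma_N}.
\]

\begin{thm}\label{t_EK}
For every $q\ge2$ there is $\beta_0<\infty$ such that, for every fixed $\beta\ge\beta_0$,
\[
\mathbb E_{\mu_a}[\tau_a]\asymp\max_{\sigma}\mathbb E_\sigma[\tau_a]\asymp\lambda_N^{-1}\asymp t_N^{\rm mix}\asymp\theta_N .
\]
\end{thm}

\begin{rem}
For $q=2$ the dynamics is attractive, so the maximum is attained at the monochromatic configuration of color $a$. We expect $\theta_N\lambda_N$ to converge to a constant involving the mobility of a step, but we do not prove that this limit exists.
\end{rem}

\subsection{Main results: model reduction and transition path}
Let $X(\cdot)$ be the Markov chain on $\Z_q$ that jumps to each other color at rate $1/q$.

\begin{thm}\label{t_MC}
Let $\beta\ge\beta_0$ and start the dynamics from $\mu_a$.
\begin{enumerate}
\item The ratio $\tau_a/\mathbb E_{\mu_a}[\tau_a]$ converges in law to an exponential variable of mean one.
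\item For all $0\le t_1<\dots<t_k$ and all colors $a_1,\dots,a_k$,
\[
\mathbb P_{\mu_a}\big[\sigma(t_i/\lambda_N)\in\V_{a_i}\text{ for all }i\big]\longrightarrow\mathbb P_a\big[X(t_i)=a_i\text{ for all }i\big].
\]
\end{enumerate}
\end{thm}

The set $\mathcal G$ of \emph{gateway configurations} is specified in Definition \ref{d_gate}. Once its small excitations are erased, such a configuration consists of a slab of one color $b\ne a$ in a background of color $a$. One face of the slab is flat, and the other carries two opposite steps at macroscopic distance.

\begin{thm}\label{t_path}
Let $\beta\ge\beta_0$. Under $\mathbb P_{\mu_a}$, the dynamics visits $\mathcal G$ before $\tau_a$ with probability $1-o(1)$.
\end{thm}

\subsubsection*{Outlook of proofs}
Section \ref{s_out} reduces Theorems \ref{t_EK} and \ref{t_MC} to two estimates on the Dirichlet form. Sections \ref{s_gas} and \ref{s_land} describe the free energy landscape. Sections \ref{s_av} and \ref{s_can} prove the estimate that bounds the transition time from above. Sections \ref{s_gate} and \ref{s_test} prove the opposite estimate and Theorem \ref{t_path}.

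\section{Outline of the Proof}\label{s_out}

\subsection{Two estimates on the Dirichlet form}
Write $\|\cdot\|$ for the norm of $L^2(\mu)$. The Dirichlet form is
\[
\D(f)=\sum_{\{\sigma,\zeta\}:\,\sigma\sim\zeta}\min\{\mu(\sigma),\mu(\zeta)\}\,(f(\sigma)-f(\zeta))^2 .
\]
A \emph{floor} is a set $\T_N^2\times\{z\}$. Let $\mathcal U_a\subseteq\V_a$ be the set of configurations in which every floor has at most $N^2/(100q)$ sites of color different from $a$.

\begin{prop}[Test function]\label{p_test}
There is $f_a:\mathcal X\to[0,1]$, equal to $1$ on $\V_a$ and to $0$ on $\breve\V_a$, with $\D(f_a)\lesssim\theta_N^{-1}$.
\end{prop}

\begin{prop}[Flow estimate]\label{p_flow}
There are disjoint sets $\mathcal P_a$ with $\mu(\mathcal P_a\cap\mathcal U_a)=1/q-o(1)$ such that, for all $a,b$ and $f$,
\[
\big(\mu(f\mid\mathcal P_a)-\mu(f\mid\mathcal P_b)\big)^2\lesssim\theta_N\,\D(f).
\]
\end{prop}

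In particular, $\mathcal P_a$, $\mathcal U_a$ and $\V_a$ differ by sets of measure $o(1)$. By the Dirichlet principle, the two propositions give $\mathrm{Cap}(\V_a,\breve\V_a)\asymp\theta_N^{-1}$.

\subsection{Absence of other deep valleys}
Let $a(\sigma)$ be the most frequent color on floor $0$, with ties broken arbitrarily. Put $\Pi f(\sigma)=\mu(f\mid\mathcal U_{a(\sigma)})$. The next result adapts the depth estimate of \cite{NZ,KS3} to positive temperature by the path method of \cite{JS}.

\begin{prop}\label{p_depth}
For every $f$, we have $\|f-\Pi f\|^2\le e^{-N^2}\theta_N\D(f)$.
\end{prop}

\begin{proof}
Sample $\sigma$ from $\mu$, put $a=a(\sigma)$, and sample $\zeta$ from $\mu(\,\cdot\mid\mathcal U_a)$. Replace the spins of $\sigma$ by those of $\zeta$ one at a time, treating the floors in the order $1,\dots,N-1,0$ and each floor row by row. Fix a time, and let $A$ be the set of replaced sites.

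Let $\mu_A^\xi$ be the Gibbs measure in $A$ with boundary condition $\xi$. Let $k(\xi)$ count the edges from $A$ to sites of $A^c$ where $\xi\ne a$. Expanding $e^{-\beta\one\{s\ne t\}}=e^{-\beta}+(1-e^{-\beta})\one\{s=t\}$ shows that the partition function is largest for a constant boundary condition. Hence
\[
e^{-\beta k(\xi)}\mu_A^a\le\mu_A^\xi\le e^{2\beta k(\xi)}\mu_A^a .
\]
At most $CN$ horizontal edges leave $A$. On each vertical line either no edge or two edges leave $A$, and in the second case one of them ends on floor $0$. Therefore $k(\sigma)\le(2-1/q)N^2+CN$. The vertical edges leaving $A$ end on at most three floors, so $k(\zeta)\le 6N^2/(100q)+CN$.

Consequently, the probability that $a(\sigma)=a$ and that the current configuration is $\omega$ is either zero or at most
\[
\frac{\mu(\omega)}{\mu_A^\omega(\omega_A)}\cdot 2q\max_{\xi\in\mathcal U_a}\mu_A^\xi(\omega_A)\le\mu(\omega)\,e^{\beta(2-\frac1{2q})N^2}.
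\]
The Cauchy--Schwarz inequality along the path gives
\[
\|f-\Pi f\|^2\le E(f(\sigma)-f(\zeta))^2\lesssim N^3e^{\beta(2-\frac1{2q})N^2}\D(f).
\]
Since $\alpha_2\ge\beta-1$, the claim follows for large $\beta$.
\end{proof}

\subsection{Proof of Theorems \ref{t_EK} and \ref{t_MC}}
We assume Propositions \ref{p_test} and \ref{p_flow}.

\subsubsection*{Spectral gap}
The function $f_a$ gives $\lambda_N\lesssim\theta_N^{-1}$. Conversely, let $f$ have mean zero and norm one. By Cauchy--Schwarz, $\mu(f\mid\mathcal U_a)=\mu(f\mid\mathcal P_a)+o(1)$. Thus
\[
1\le\|f-\Pi f\|+\max_{a,b}|\mu(f\mid\mathcal U_a)-\mu(f\mid\mathcal U_b)|\lesssim(\theta_N\D(f))^{1/2}+o(1),
\]
and so $\lambda_N\asymp\theta_N^{-1}$.

\subsubsection*{Model reduction}
Let $E$ be the span of the eigenfunctions of the negative generator with eigenvalue below $e^{N^2}/\theta_N$. Proposition \ref{p_depth} gives $\dim E\le q$. By Proposition \ref{p_test}, $f_a$ and hence $\one_{\V_a}$ are at distance $o(1)$ from $E$. The projections of the $q$ indicators therefore form a basis of $E$, and permutations of the colors permute this basis. The mean-zero part of this representation is irreducible, so it is an eigenspace, with eigenvalue $\lambda_N$. It follows that the semigroup at time $t/\lambda_N$ maps $\one_{\V_a}$ to $\frac1q+e^{-t}(\one_{\V_a}-\frac1q)$, up to $o(1)$ in $L^2(\mu)$. The Markov property now gives Theorem \ref{t_MC}(2).

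\subsubsection*{Mixing time}
At times $t\ge\theta_N$, the eigenfunctions outside $E$ contribute at most $\exp(-e^{N^2})/\min\mu=o(1)$ to the transition density with respect to $\mu$. So the total variation distance to equilibrium at time $\theta_N+t$ is $e^{-\lambda_Nt}$ times the distance at time $\theta_N$, up to $o(1)$. Hence $t_N^{\rm mix}\lesssim\theta_N$. The bound $t_N^{\rm mix}\ge\lambda_N^{-1}\log2$ is general.

\subsubsection*{Transition time}
From any starting point, $\sigma(t_N^{\rm mix})\in\breve\V_a$ with probability at least $1/5$. Thus $\tau_a/\theta_N$ has a uniform exponential tail. In equilibrium, passages from $\V_a$ to $\breve\V_a$ begin at rate $\mathrm{Cap}(\V_a,\breve\V_a)\le\D(f_a)$, so that $\mathbb P_{\mu_a}[\tau_a\le t]\lesssim t/\theta_N$. This completes Theorem \ref{t_EK}.

Finally, let $u_t(\sigma)=\mathbb P_\sigma[\tau_a>t]$ and $U(t)=\mu_a(u_t)$. The spectral theorem for the killed chain gives $\D(u_t)\le1/t$. By Proposition \ref{p_depth}, $\|u_t-U(t)\one_{\V_a}\|=o(1)$ for $t\ge\theta_N/N$. Reversibility gives $\mu(u_{t+s})=\mu(u_tu_s)$, whence $U(t+s)=U(t)U(s)+o(1)$. Every subsequential limit of $\tau_a/\theta_N$ is therefore exponential. The two bounds above show that it is non-degenerate and that the means converge. This proves Theorem \ref{t_MC}(1).\qed

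\section{Polymer Gases}\label{s_gas}

One lemma will serve in dimensions three, two and one.

\begin{defn}
A \emph{polymer gas} on $\T_N^d$, $d\le3$, has a countable set of polymers $\gamma$. Each has an activity $w(\gamma)$ and a non-empty connected support $[\gamma]$ of cardinality $|\gamma|$. A configuration $\eta$ is a family of polymers with disjoint supports, and its weight is
\[
\mathsf w(\eta)=\prod_{\gamma\in\eta}w(\gamma)\,\exp\sum_XU_X(\eta).
\]
Here $X$ runs over connected sets. The real number $U_X(\eta)$ depends only on the polymers of $\eta$ that meet $X$, and vanishes if there are none. Put $\Xi=\sum_\eta\mathsf w(\eta)$. The gas is \emph{$m$-dilute} if, for every point $u$,
\[
\sum_{\gamma:\,u\in[\gamma]}|w(\gamma)|e^{m|\gamma|}\le1,\qquad\sum_{X\ni u}\|U_X\|_\infty e^{m|X|}\le1 .
\]
\end{defn}

We write $\bar w(\gamma)=w(\gamma)e^{|\gamma|}$, $\omega_u(\gamma)=e^{2|\gamma|-d(u,[\gamma])}$ and $\nabla_\gamma g(\eta)=g(\eta\cup\gamma)-g(\eta)$.

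\begin{lem}\label{l_gas}
There is $m_0$ such that every $m$-dilute gas with $m\ge m_0$ has the following properties.
\begin{enumerate}
\item For complex activities, $\log\Xi=\sum_X\psi(X)$ with $\sum_{X\ni u}|\psi(X)|e^{m|X|/2}\le1$. The term $\psi(X)$ is analytic in the activities. It is determined, in a translation covariant way, by the polymers and potentials supported in $X$. If $U=0$, it vanishes unless $X$ is a union of supports.
\item Let the activities be positive and $P=\mathsf w/\Xi$. Adding a compatible polymer $\gamma$ multiplies $\mathsf w$ by a factor between $e^{-|\gamma|}w(\gamma)$ and $\bar w(\gamma)$. For every family $\xi$ and every $g\ge0$,
\begin{equation}\label{e_Pei}
E\Big[\one_{\xi\subseteq\eta}\exp\sum_{\gamma\in\eta\setminus\xi}g(\gamma)\Big]\le\prod_{\gamma\in\xi}\bar w(\gamma)\cdot\exp\sum_\gamma\bar w(\gamma)(e^{g(\gamma)}-1).
\end{equation}
For every set $\mathcal Q$ of polymers, $P[\eta\cap\mathcal Q=\emptyset]\ge\exp(-\sum_{\mathcal Q}\bar w)$.
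\item Suppose in addition that there are finitely many polymers. If $|\nabla_\gamma g|\le\omega_u(\gamma)$ for all $\gamma$, then for every $F$,
\[
|\mathrm{Cov}(F,g)|\le2E\sum_{\gamma\in\eta}\omega_u(\gamma)\,|F(\eta)-F(\eta\setminus\gamma)| .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Expand $\prod_X(1+(e^{U_X}-1))$, and group the polymers and the selected sets $X$ into components under intersection. Then $\Xi$ is the partition function of a gas of disjoint connected sets $Y$, with activities
\[
|\zeta(Y)|\le e^{-m|Y|}\prod_{[\gamma]\subseteq Y}(1+|w(\gamma)|e^{m|\gamma|})\prod_{X\subseteq Y}(1+2\|U_X\|_\infty e^{m|X|})\le e^{-(m-3)|Y|}.
\]
For large $m$, the Koteck\'y--Preiss theorem \cite{KP} writes $\log\Xi$ as a sum over clusters $(Y_1,\dots,Y_k)$. It also states that the absolute values of the terms whose union contains $u$, multiplied by $e^{\frac m2\sum|Y_i|}$, sum to at most one. Let $\psi(X)$ collect the clusters with union $X$.

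(2) Adding $\gamma$ changes $\sum_XU_X$ by at most $2e^{-m}|\gamma|$. This gives the first claim, and hence $P[\xi\subseteq\eta]\le\prod_\xi\bar w$. Expanding $\prod(1+(e^{g}-1))$ gives \eqref{e_Pei}. Deleting the polymers of $\mathcal Q$ gives the last claim.

(3) We use the birth-and-death dynamics of the gas, as in \cite{FFG}. Let $\mathsf b(\gamma\mid\eta)=\mathsf w(\eta\cup\gamma)/\mathsf w(\eta)$, with value zero if $\gamma$ is incompatible with $\eta$. The generator
\[
\mathcal Lh(\eta)=-\sum_{\gamma\in\eta}\nabla_\gamma h(\eta\setminus\gamma)+\sum_\gamma\mathsf b(\gamma\mid\eta)\nabla_\gamma h(\eta)
\]
is irreducible and reversible for $P$. Solve $-\mathcal Lh=g-Eg$. Then
\[
\mathrm{Cov}(F,g)=E\sum_{\gamma\in\eta}\nabla_\gamma F(\eta\setminus\gamma)\,\nabla_\gamma h(\eta\setminus\gamma),
\]
so it suffices to show that $M=\max|\nabla_\gamma h(\eta)|/\omega_u(\gamma)$ is at most $2$.

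If $\gamma$ and $\gamma'$ are compatible, only the sets $X$ meeting both can make $\mathsf b(\gamma\mid\eta\cup\gamma')$ differ from $\mathsf b(\gamma\mid\eta)$. In all cases the difference is at most $4|\gamma|\bar w(\gamma)e^{-md([\gamma],[\gamma'])}$. Since $d(u,[\gamma'])\le d(u,[\gamma])+|\gamma|+d([\gamma],[\gamma'])$, we get
\[
\sum_\gamma|\mathsf b(\gamma\mid\eta\cup\gamma')-\mathsf b(\gamma\mid\eta)|\,\omega_u(\gamma)\le Ce^{-m}|\gamma'|e^{-d(u,[\gamma'])}\le\tfrac12\omega_u(\gamma').
\]
Let the maximum $M$ be attained at $(\eta,\gamma')$, and write $k=\nabla_{\gamma'}h$. We may assume $k(\eta)\ge0$. Then
\begin{align*}
-\nabla_{\gamma'}g(\eta)={}&-k(\eta)+\sum_{\gamma\in\eta}[k(\eta\setminus\gamma)-k(\eta)]+\sum_\gamma\mathsf b(\gamma\mid\eta\cup\gamma')[k(\eta\cup\gamma)-k(\eta)]\\
&+\sum_\gamma[\mathsf b(\gamma\mid\eta\cup\gamma')-\mathsf b(\gamma\mid\eta)]\nabla_\gamma h(\eta).
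\end{align*}
The first two sums are non-positive. So the right-hand side is at most $-\frac12M\omega_u(\gamma')$, which gives $M\le2$.
\end{proof}

\begin{notation}
In the expansions below, a term indexed by a set of at most $\ell$ points feels neither the periodicity nor our cutoffs on sizes. Such terms do not depend on $N$, and they define potentials on the infinite lattice. Larger sets contribute $O(N^3e^{-c\beta\ell})=o(1)$ to the logarithm of the weight of anything that fits in $\Lambda$. We discard the terms whose projection on the periodic directions has more than $\ell$ points, and absorb such changes into factors $1+o(1)$.
\end{notation}

\section{Free Energy of Contours, Walls and Steps}\label{s_land}

\subsection{Contours}
A \emph{cube} is a set $v+\{0,1\}^3$, identified with $v$. Let $\partial\sigma$ be the set of cubes on which $\sigma$ is not constant. Link two bichromatic edges if they lie in a common cube. A \emph{contour} $\gamma$ is a component for this relation, together with the $\Z_q$-valued increments of $\sigma$ on its edges. It has $H(\gamma)$ edges, and its support consists of the cubes that contain one of them.

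The increments of a contour sum to zero around every face. We call $\gamma$ \emph{small} if $\diam[\gamma]\le\ell$. A small contour is the gradient of a unique function vanishing outside its bounding box, which we also denote by $\gamma$. The \emph{skeleton} $\hat\sigma$ is $\sigma$ minus the sum of its small contours. We set $\mathcal P_a=\{\sigma:\hat\sigma\equiv a\}$.

For any $S\in\mathcal X$, consider the gas of small contours whose supports avoid $\partial S$, with activities $e^{-\beta H(\gamma)}$ and $U=0$. It is $c\beta$-dilute. Denote its law by $P_S$ and its partition function by $\Xi(S)$, and write $S+\eta$ for $S+\sum_{\gamma\in\eta}\gamma$. By Lemma \ref{l_gas}(1),
\begin{equation}\label{e_W}
W(S):=e^{-\beta H(S)}\frac{\Xi(S)}{\Xi(0)}=\exp\Big(-\beta H(S)-\sum_{X\cap\partial S\ne\emptyset}\phi(X)\Big),\qquad\sum_{X\ni v}|\phi(X)|e^{c\beta|X|}\le1 .
\end{equation}

\begin{lem}\label{l_cont}
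The skeletons with $H(S)=k$ have total weight $\sum W(S)\le qe^{-(\beta-C)k}$. Uniformly in $S\in\mathcal X$ and $\eta$,
\begin{equation}\label{e_muW}
\mu(S+\eta)=(1/q+o(1))\,W(S)P_S(\eta).
\end{equation}
For every $B\subseteq\Lambda$,
\begin{equation}\label{e_conc}
P_S\big[S+\eta\text{ differs from }S\text{ at more than }|B|/(100q)\text{ sites of }B\big]\le e^{-c|B|/\ell^3}.
\end{equation}
In particular, $\mu(\mathcal P_a\cap\mathcal U_a)=1/q-o(1)$.
\end{lem}

\begin{proof}
A skeleton with $H=k$ has at most $4k/\ell$ contours. Their positions can be chosen in at most $N^{12k/\ell}\le e^k$ ways, so there are at most $qC^k$ such skeletons. This proves the first claim. A non-constant skeleton has $k\ge\ell/4$, so all skeletons together have weight $q+o(1)$, and \eqref{e_muW} follows. For \eqref{e_conc}, apply \eqref{e_Pei} with $g(\gamma)=(2\ell)^{-3}|B\cap\{\gamma\ne0\}|\le1$. The exponent on the right of \eqref{e_Pei} is at most $e^{-c\beta}(2\ell)^{-3}|B|$, and Markov's inequality concludes.
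\end{proof}

\subsection{Sheets and walls}
Fix colors $a\ne b$. A \emph{sheet} is a configuration $I$ on $\T_N^2\times\Z$ that equals $b$ far below and $a$ far above. Its \emph{excess} is $e(I)=H(I)-N^2$. The \emph{height} of the column over $u\in\T_N^2$ is
\[
h_I(u)=\#\{z\ge0:I(u,z)\ne a\}-\#\{z<0:I(u,z)=a\}.
\]
A column is \emph{simple} if it changes color exactly once.

The \emph{block} $u$ consists of the four columns over $u+\{0,1\}^2$. Let $n_I(u)+1$ be the number of cubes of $\partial I$ in this block. The block is \emph{flat} if $n_I(u)=0$, that is, if its four columns are simple and equal. We have $ce(I)\le\sum_un_I(u)\le Ce(I)$.

The \emph{halo} of a non-flat block $u$ is the ball of radius $\sqrt{n_I(u)}$ around $u$, and the \emph{support} $[I]$ is the union of the halos. A \emph{wall} is a component of the non-flat blocks under the relation of having intersecting halos; its support is the union of these halos. This is a version of Dobrushin's groups of walls. We record two geometric facts.

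\subsubsection*{Connectivity}
Let $Y$ be the support of a wall, or the whole torus. The cubes of $\partial I$ in the flat blocks of $Y$ are joined, over $Y$, within one contour. Indeed, connect two such blocks by a path of columns in the blocks of $Y$. In the vertical strip over this path the top and bottom colors differ. By planar duality, a chain of bichromatic edges runs from the first column to the last.

Suppose that $I$ has a flat block. Every other contour then lies in the non-flat blocks of a single wall, and we call it \emph{floating}. Its increments sum to zero along every column, so it is the gradient of a finitely supported function. A sheet is \emph{connected} if it has only one contour. For such a sheet, the cubes over the support of a wall form a connected set. Hence, up to vertical translation, there are at most $C^k$ possible walls of excess $k$ whose support contains a given point.

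\subsubsection*{Gluing}
Suppose that each column is simple in at least one of two sheets $I$ and $J$. Define $I\oplus J$ column by column, by translating the column of one sheet by the height of the simple column of the other. Heights add under this operation. If $[I]\cap[J]=\emptyset$, then $n$ and $e$ add as well.

Conversely, consider a wall of $I$ whose support has diameter less than $N/2$. The restriction of the gradient of $h_I$ to its blocks sums to zero around every block. It is thus the gradient of a function vanishing outside the bounding rectangle of the support. Using this function as heights gives a unique decomposition $I=J\oplus\gamma$, where $\gamma$ has only this wall and has height zero outside the rectangle.

Such a sheet $\gamma$ is a \emph{small wall} if it is connected and $\diam[\gamma]\le\ell$. For any sheet $I$, let $\hat I$ be obtained by subtracting the small contours. The \emph{terrace} $\check I$ is obtained from $\hat I$ by splitting off all small walls.

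A small wall $\gamma$ is \emph{admissible} for a sheet $T$ if $[\gamma]\cap[T]=\emptyset$ and $\gamma$ has height zero on the blocks of $[T]$. If $T$ is a connected terrace, the second condition follows from the first, since no wall of $T$ fits in the rectangle of $\gamma$. The connected sheets with terrace $T$ are then exactly the sheets $T\oplus\eta$, where $\eta$ is a family of admissible walls with disjoint supports. A small wall has at most $C\ell^4$ cubes over its support. So $\partial(T\oplus\eta)$ always stays within vertical distance $\ell^7$ of $\partial T$.

\subsubsection*{Weights}
Define $W(I)$ by the right-hand side of \eqref{e_W}. Group the sets $X$ by their projection $Y$ on $\T_N^2$, and subtract the corresponding terms for a flat sheet. This gives
\begin{equation}\label{e_Phi}
W(I)=\exp\Big(-\alpha_0N^2-\beta e(I)+\sum_Y\Phi_Y(I)\Big),\qquad|\Phi_Y(I)|\le e^{-c\beta|Y|}\sum_{u\in Y}n_I(u),
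\end{equation}
with $\alpha_0=\beta+O(e^{-c\beta})$. The term $\Phi_Y(I)$ depends only on the blocks of $Y$, up to vertical translation. For a set $R\subseteq\T_N^2$, define the \emph{mass}
\[
M_T(R)=\sum_{u\in[T]\cap R}(1+n_T(u)).
\]
The total mass is at most $Ce(T)$.

\begin{lem}\label{l_wall}
For every sheet $T$, the ratio $W(T\oplus\eta)/W(T)$ is the weight of a $c\beta$-dilute gas of admissible walls, with $\bar w(\gamma)\le e^{-(\beta-C)e(\gamma)}$. Moreover, uniformly in $T$,
\begin{equation}\label{e_WW}
\sum_\eta W(T\oplus\eta)=(1+o(1))e^{-\alpha_2N^2}\W(T),\qquad\W(T):=\exp\Big(-\beta e(T)+\sum_R\Psi_R(T)\Big).
\end{equation}
Here $R$ runs over rectangles. The term $\Psi_R(T)$ depends only on $[T]\cap R$ and on the blocks of $R$ up to vertical translation. It is covariant under horizontal lattice symmetries, and
\begin{equation}\label{e_Psi}
|\Psi_R(T)|\le e^{-c\beta(1+\diam R)}M_T(R).
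\end{equation}
\end{lem}

\begin{proof}
Put $w(\gamma)=\exp(-\beta e(\gamma)+\sum_{Y\subseteq[\gamma]}\Phi_Y(\gamma))$. Put $U_Y^T(\eta)=0$ if $Y\subseteq[\gamma]$ for some $\gamma\in\eta$, and otherwise $U_Y^T(\eta)=\Phi_Y(T\oplus\eta)-\Phi_Y(T)$. These define the required weight.

If $U_Y^T(\eta)\ne0$, then $Y$ meets some $[\gamma]$ without being contained in it. No halo then contains $Y$, so $n\le|Y|^2$ on $Y$ and $|U_Y^T|\le2|Y|^3e^{-c\beta|Y|}$. The gas is therefore $c\beta$-dilute.

Let $\psi^T$ be given by Lemma \ref{l_gas}(1), and let $\psi^0$ be its value for a flat sheet. We have $\psi^T(Y)=\psi^0(Y)$ unless the bounding rectangle of $Y$ meets $[T]$. Define
\begin{equation}\label{e_a2}
\alpha_2=\alpha_0-\sum_{Y\subseteq\Z^2:\,0\in Y}\psi^0(Y)/|Y| .
\end{equation}
Let $\Psi_R(T)$ be the sum of $\Phi_Y(T)+\psi^T(Y)-\psi^0(Y)$ over the sets $Y$ with bounding rectangle $R$. All the claims follow.
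\end{proof}

We denote the law of this gas by $Q_T$.

\subsection{Steps and kinks}
We use coordinates $(x,y,z)$. A \emph{step} is a connected sheet $T$ over the cylinder $\T_N\times\Z$ that has exactly one wall, and is flat at height $1$ for $y\ll0$ and at height $0$ for $y\gg0$. Its excess $e(T)\ge N$ counts all bichromatic edges except one vertical edge per column, and $\W(T)$ is defined as in \eqref{e_WW}. Its \emph{position} is
\[
y_T(x)=\#\{y\ge0:T(x,y,0)\ne a\}-\#\{y<0:T(x,y,0)=a\}.
\]

\emph{Slice} $x$ is the plane of sites with first coordinate $x$, and \emph{row} $x$ is the set of blocks with first coordinate $x$. Put $k(x)=\sum_yn_T(x,y)-1\ge0$. Row $x$ is \emph{straight} if $k(x)=0$. In that case the slices $x$ and $x+1$ coincide, and their columns are simple with heights $\one\{y<y_T(x)\}$.

To each non-straight row attach the interval $[x-k(x)-5,x+k(x)+5]$. It contains all rows reached by the halos of row $x$, or by halos of straight rows that intersect them. A \emph{kink} $\gamma$ is a component of the non-straight rows under intersection of these intervals. Its support $[\gamma]\subseteq\T_N$ is the union of the intervals. We identify the kink with the configuration in the rows of $[\gamma]$, up to translation in $y$.

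Let $e(\gamma)\ge1$ be the energy of a kink in excess of that of a straight step. Let $\Delta(\gamma)$ be the increment of $y_T$ across it, which is zero if $[\gamma]=\T_N$. Then $|\Delta(\gamma)|\le e(\gamma)$ and $|\gamma|\le Ce(\gamma)$. There are at most $C^k$ kinks of excess $k$ whose support contains a given point. The \emph{unit kinks} are the plain jumps with $e=1$ and $\Delta=\pm1$.

All straight rows belong to one contour and one wall, and any further contour or wall would be confined to a single kink. So the conditions defining a step can be checked kink by kink. Steps up to translation in $y$ thus correspond bijectively to families $\eta$ of kinks with disjoint supports and $\sum_{\gamma\in\eta}\Delta(\gamma)=0$.

The definition of the supports has the following consequence, for an interval $J$ and $r\ge0$:
\begin{equation}\label{e_halo}
\parbox{0.82\textwidth}{the kinks whose supports miss some point within distance $r$ of $J$ contribute at most $C(|J|+r)^2$ in total to $M_T(J\times\Z)$.}
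\end{equation}
Indeed, if the halos of a row $x$ of such a kink reach $J$, then $k(x)\le\sqrt{k(x)+1}+|J|+r$. There are at most $C(|J|+r)$ such rows, and each carries mass at most $C(|J|+r)$.

Let $\mathsf Z=\sum_T\W(T)$, where the sum is over steps up to translation in $y$, and let $\mathsf P=\W/\mathsf Z$.

\begin{lem}\label{l_step}
We have $\mathsf Z\asymp N^{-1/2}e^{-\alpha_1N}$. Under $\mathsf P$, the kinks form a $c\beta$-dilute gas conditioned on $\sum\Delta=0$, with $|\log w(\gamma)+\beta e(\gamma)|\le e(\gamma)$. The bound \eqref{e_Pei} holds for $\mathsf P$ with an additional factor $2$.
\end{lem}

\begin{proof}
Let $\Theta_J(T)$ be the sum of $\Psi_R(T)$ over the rectangles projecting onto the interval $J$ of the $x$-axis, minus the same sum for a straight step. It depends only on the kinks meeting $J$, and
\[
|\Theta_J(T)|\le e^{-c\beta|J|}M_T(J\times\Z).
\]
Write the weight of a straight step as $e^{-\alpha_*N}$, where $\alpha_*=\beta+O(e^{-c\beta})$. As in Lemma \ref{l_wall}, include the terms with $J\subseteq[\gamma]$ in $w(\gamma)$ and regard the other terms as potentials. By \eqref{e_halo}, the resulting gas is $c\beta$-dilute.

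Drop the constraint on $\sum\Delta$, and multiply $w(\gamma)$ by $s^{e(\gamma)}e^{it\Delta(\gamma)}$. For a suitable $C$, the gas remains $m_0$-dilute when $|s|\le e^{\beta-C}$ and $|\mathrm{Im}\,t|\le1$. By Lemma \ref{l_gas}(1), its partition function is $\exp(Np(s,t)+o(1))$, where $p$ is analytic, bounded by one and independent of $N$. It is $2\pi$-periodic in $t$. By reflection in $x$, it is even in $t$ and real for real arguments.

The coefficient of $s$ in $p$ comes from single kinks with $e=1$. It therefore has the form $p_0+p_1\cos t$ with $p_1\ge ce^{-\beta}$. By Cauchy's estimate, the higher powers of $s$ sum at $s=1$ to an even function that is $O(e^{-2\beta})$ on the strip. Hence $p(1,0)-p(1,t)\asymp t^2$ for $t\in[-\pi,\pi]$.

Let $Z_j$ be the total weight of the families with $\sum\Delta=j$. Fourier inversion gives
\[
Z_0=\frac{1+o(1)}{2\pi}\int_{-\pi}^\pi e^{Np(1,t)}dt\asymp N^{-1/2}e^{Np(1,0)},\qquad Z_j\le2Z_0 .
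\]
This proves the first claim, with
\begin{equation}\label{e_a1}
\alpha_1=\alpha_*-p(1,0).
\end{equation}
Deleting a family $\xi$ of kinks gives $\mathsf P[\xi\subseteq\eta]\le\prod_\xi\bar w\cdot\max_jZ_j/Z_0$, which implies the last claim.
\end{proof}

\section{Averaging of the Dirichlet Form}\label{s_av}

\subsection{Two elementary moves}
A \emph{line} is a sequence of colors indexed by $\Z$ with finitely many changes of color. The first move is \emph{painting}: overwriting a half-line with the color that the line has at that end never increases the number of changes.

The second move \emph{shifts} a line $l$ by one unit, through the partial shifts $s\mapsto l(s-\one\{s\ge s_0\})$ with $s_0$ decreasing. If $l$ has $j$ changes, this takes $j$ single-site updates and keeps the number of changes equal to $j$.

We shall treat parallel lines, indexed by $\Z^2$, one after another in lexicographic order. At any moment the \emph{front} consists of the four adjacent pairs that contain the current line, and of the adjacent pairs made of a finished and an untouched line.

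\begin{lem}\label{l_shift}
\leavevmode
\begin{enumerate}
\item Consider two lines with $j$ and $j'$ changes. If each is unshifted or fully shifted, their Hamming distance exceeds its original value by at most $\min\{j,j'\}$. If one of them is partly shifted instead, the bound is $\min\{j,j'\}+1$.
\item Let $g\ge0$ be a function on the lines. The sum of $\min\{g(l),g(l')\}$ over any set of front pairs is at most $\frac67$ times the sum of $g$ over the lines involved.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Two partial or full shifts of one line differ in at most $j$ places. Applying the same partial shift to both lines increases their distance by at most one, and the same full shift preserves it. Now bring either line to the state of the other.

(2) Let the current line be $(0,0)$. The pairs not containing it are $\{(0,i),(1,i)\}$ for $i<0$ and $\{(-1,i),(0,i)\}$ for $i>0$. So the front is a forest whose trees have at most seven vertices. Root each tree at a maximum of $g$, and charge each edge to its endpoint farther from the root.
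\end{proof}

\subsection{Averaging over contours}
Fix $f:\mathcal X\to\mathbb R$, and put $\bar f(S)=\sum_\eta P_S(\eta)f(S+\eta)$ for all $S\in\mathcal X$. For the constant configuration $a$ we have $\bar f(a)=\mu(f\mid\mathcal P_a)$.

\begin{prop}\label{p_av1}
There is $G\ge0$ with $\sum_{S,v}G(S,v)\lesssim\D(f)$ such that, whenever $S$ and $S'$ differ only at $v$,
\begin{equation}\label{e_av1}
W(S)\,(\bar f(S)-\bar f(S'))^2\le G(\hat S,v)+G(\hat S',v).
\end{equation}
\end{prop}

\begin{proof}
Condition $P_S$ and $P_{S'}$ on having no contour in the eight cubes that contain $v$. This gives the same law $P^*$ in both cases, with bounded densities. Apply Lemma \ref{l_gas}(3) to these densities. Then $|\bar f(S)-\bar f(S')|$ is at most
\[
E^*|f(S+\eta)-f(S'+\eta)|+C\sum_{R\in\{S,S'\}}E_R\sum_{\gamma\in\eta}\omega_v(\gamma)|f(R+\eta)-f(R+\eta-\gamma)| .
\]
By \eqref{e_Pei}, $E_R\sum_{\gamma\in\eta}e^{4|\gamma|+\beta H(\gamma)/2-d(v,[\gamma])}\le C$. The Cauchy--Schwarz inequality, \eqref{e_muW} and $W(S)\asymp W(S')$ now give \eqref{e_av1}, with $G(S,v)$ a constant multiple of
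\[
\sum_{\sigma:\,\hat\sigma=S}\mu(\sigma)\Big[\sum_{\zeta}(f(\sigma)-f(\zeta))^2+\sum_{\gamma}e^{-d(v,[\gamma])-\beta H(\gamma)/2}(f(\sigma)-f(\sigma-\gamma))^2\Big].
\]
Here $\zeta$ runs over the updates of $\sigma$ at $v$, and $\gamma$ over the small contours of $\sigma$.

It remains to bound the sum of the second terms. Paint the box of the function $\gamma$ with color $0$ in lexicographic order, producing functions $\gamma_t$. On every lattice line this overwrites a half-line, so $H(\gamma_t)\le H(\gamma)$. Since $H$ is subadditive, the path $\sigma-\gamma+\gamma_t$ joins $\sigma$ to $\sigma-\gamma$ without exceeding the energy $H(\sigma)$. Its length is at most $CH(\gamma)^3$. An edge of this path, together with $\gamma$, determines $\sigma$. After summation over $v$ and Cauchy--Schwarz along the path, each term of $\D(f)$ receives a coefficient at most $\sum_kC^ke^{-\beta k/2}\le1$.
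\end{proof}

\subsection{Erasing a wall}
Erasing a wall is harder than erasing a contour, because the walls that it encloses must be moved vertically. Let $I=J\oplus\gamma$, where $\gamma$ is a small wall of $I$.

First consider $\gamma$ alone. Paint the floors $z\ge0$ with $a$ from the top down, and then the floors $z<0$ with $b$ from the bottom up. Treat each floor in lexicographic order over the rectangle of $\gamma$. There are at most $Ce(\gamma)^3$ stages. The resulting sheets $\gamma_t$ satisfy $e(\gamma_t)\le e(\gamma)$, and their simple columns stay simple, so $J\oplus\gamma_t$ is defined.

When the current column is not simple in $J$, passing to the next stage shifts that column by at most one unit. We realize this shift by single-site updates as above. This defines a path $(S_t)$ from $I$ to $J$.

Let $B_t$ be the set of blocks that contain a front pair and on which $\gamma$ is flat with non-zero height. Then $|B_t|\le C|\gamma|$. We call $(I,\gamma)$ \emph{regular} if all the walls of $J$ whose supports meet some $B_t$ are small. In that case, let $K_t$ be the total excess of the walls of $J$ whose supports meet $B_t$, and put $k_t=e(\gamma)+K_t$.

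\begin{lem}\label{l_erase}
For a regular pair $(I,\gamma)$,
\begin{equation}\label{e_erase}
W(S_t)\gtrsim W(I)\exp(-\tfrac67\beta K_t-Ck_t).
\end{equation}
Among regular pairs with $\hat I=I$, at most $C^k$ triples $(I,\gamma,t)$ have $k_t=k$, a given updated site, and a given value of $\hat S_t$. The same holds with $\hat S_{t+1}$.
\end{lem}

\begin{proof}
The number of changes in each column of $S_t$ is that in $J$ or in $\gamma_t$. If two adjacent columns are simple and equal in $J$, the horizontal energy between them is that of $\gamma_t$.

Any other adjacent pair is simple and equal in $\gamma$. Its energy in $S_t$ equals its energy in $J$ unless it is a front pair in a block of $B_t$. Let such a pair have $j$ and $j'$ changes, and suppose that it does not contain the current column. Its energy changes only if its heights in $\gamma_t$ differ by one. It then increases by at most $\min\{j,j'\}$, of which one unit is already counted in $e(\gamma_t)$. The numbers $j-1$ of the columns involved sum to at most $K_t$. Lemma \ref{l_shift} therefore gives
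\[
e(S_t)\le e(J)+e(\gamma_t)+\tfrac67K_t+8\le e(I)+\tfrac67K_t+8 .
\]

Let $Z$ be the union of $[\gamma]$, $B_t$ and the supports counted in $K_t$. It is connected, since the front must cross a non-flat block of $\gamma$ to reach height zero. We have $|Z|\le Ck_t$, and the sums of $n_I$ and $n_{S_t}$ over $Z$ are at most $Ck_t$. If $Y$ misses $Z$, then $S_t$ is a vertical translate of $I$ over $Y$, and $\Phi_Y$ is unchanged. If $Y$ meets $Z$, then the halo of a non-flat block in $Y\setminus Z$ misses $Z$, so $n\le|Y|^2$ there. By \eqref{e_Phi}, $\sum_Y|\Phi_Y(S_t)-\Phi_Y(I)|\le Ck_t$. This proves \eqref{e_erase}.

For the count, specify $\gamma$, the stage and partial shift, and the walls counted in $K_t$. Given the updated site, there are at most $C^k$ choices. They determine $S_t$ over $Z$ up to vertical translation, and the updated site fixes the translation. Every small contour of $S_t$ lies over $Z$, since otherwise it would be a small contour of $I$. So we recover $S_t$ from $\hat S_t$, and undoing the updates gives $I$.
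\end{proof}

\subsection{Averaging over walls}
For a function $F$ on sheets, put $\tilde F(T)=\sum_\eta Q_T(\eta)F(T\oplus\eta)$.

\begin{prop}\label{p_av2}
Let $G_1\ge0$. Suppose that, whenever two sheets $I$ and $I'$ differ only at $v$,
\begin{equation}\label{e_hyp}
W(I)\,(F(I)-F(I'))^2\le G_1(\hat I,v)+G_1(\hat I',v).
\end{equation}
Then there is $G_2\ge0$ with $\sum G_2\lesssim\sum G_1$ and the following property. Let $T$ and $T'$ differ at one site, in the column $u$, and let $n-1$ be the maximum of $n_T$ over the four blocks containing this column. Then
\begin{equation}\label{e_av2}
\W(T)\,(\tilde F(T)-\tilde F(T'))^2\le e^{\alpha_2N^2+Cn}\big[G_2(\check T,u)+G_2(\check T',u)\big].
\end{equation}
For a given $T$, hypothesis \eqref{e_hyp} is needed only for sheets within vertical distance $2\ell^7$ of $\partial T\cup\partial T'$.
\end{prop}

\begin{proof}
Let $v$ be the updated site. Choose a ball $B$ around $u$ of radius $C\sqrt n$ such that $[T]\cup B=[T']\cup B$. Let $\mathcal A$ be the event that no wall of $\eta$ has a rectangle meeting $B$, and let $Q^*=Q_T(\,\cdot\mid\mathcal A)$. By Lemma \ref{l_gas}(2), $\mathcal A$ has probability at least $e^{-Cn}$ under both $Q_T$ and $Q_{T'}$.

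The density of $Q^*$ with respect to $Q_{T'}$ is proportional to $\one_{\mathcal A}\exp\sum_Y(U_Y^T-U_Y^{T'})$, and only the sets $Y$ containing one of the four blocks contribute. Thus the densities $g$ of $Q^*$ with respect to $Q_T$ and $Q_{T'}$ satisfy
\[
g\le e^{Cn},\qquad|\nabla_\gamma g|\le e^{Cn}\omega_u(\gamma).
\]
The same comparison gives $\W(T)\lesssim e^{Cn}\W(T')$. By Lemma \ref{l_gas}(3),
\[
|\tilde F(T)-\tilde F(T')|\le E^*|F(T\oplus\eta)-F(T'\oplus\eta)|+e^{Cn}(X_T+X_{T'}),
\]
where
\[
X_T=E_T\sum_{\gamma\in\eta}\omega_u(\gamma)\sum_t|F(S_t)-F(S_{t+1})|
\]
and $(S_t)$ is the path that erases $\gamma$ from $T\oplus\eta$. On $\mathcal A$, the sheets $T\oplus\eta$ and $T'\oplus\eta$ differ only at $v$, so \eqref{e_hyp} applies directly to the first term.

By admissibility, the path $(S_t)$ does not alter the blocks of $[T]$, and $B_t$ misses $[T]$. So the pair $(T\oplus\eta,\gamma)$ is regular. Moreover, $\hat S_t$ and $k_t$ are the same as for the pair $(\hat T\oplus\eta,\gamma)$, and the terrace of $\hat T\oplus\eta$ is $\check T$.

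Let $C_1$ be a large constant. Since $\frac67<1$, for large $\beta$ and each fixed stage, \eqref{e_Pei} gives
\[
E_T\big[\one_{\gamma\in\eta}e^{(\frac67\beta+2C_1)K_t}\big]\le\bar w(\gamma)e^{|B_t|}.
\]
Each stage takes at most $1+K_t$ updates. Hence
\[
E_T\sum_{\gamma\in\eta}\sum_te^{4|\gamma|-d(u,[\gamma])+\frac67\beta K_t+C_1k_t}\le C .
\]
Let $v_t$ be the site updated at time $t$. Cauchy--Schwarz, \eqref{e_hyp}, \eqref{e_erase} and \eqref{e_WW} now yield \eqref{e_av2}, with $G_2(T,u)$ a constant multiple of
\[
\sum_{I:\,\hat I=I,\ \check I=T}\Big[\sum_{v\text{ in column }u}G_1(I,v)+\sum_{\gamma}\sum_te^{-d(u,[\gamma])-C_1k_t/2}\big(G_1(\hat S_t,v_t)+G_1(\hat S_{t+1},v_t)\big)\Big].
\]
Here $\gamma$ runs over the small walls of $I$ for which $(I,\gamma)$ is regular. If $C_1$ is large enough, the count in Lemma \ref{l_erase} gives $\sum G_2\lesssim\sum G_1$.
\end{proof}

\section{Canonical Paths}\label{s_can}

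We now prove Proposition \ref{p_flow}. Put $k_0=\ell^8$, and let $\mathsf f_k$ be the flat sheet at height $k$. The main step is the following estimate.

\begin{prop}\label{p_layers}
Suppose that \eqref{e_hyp} holds for the sheets whose boundaries lie between the heights $k_0/2$ and $N-k_0/2$. Then
\[
\big(\tilde F(\mathsf f_{k_0})-\tilde F(\mathsf f_{N-k_0})\big)^2\lesssim N^3e^{\alpha_2N^2+2\alpha_1N}\sum G_1 .
\]
\end{prop}

To add one layer, we open a strip bounded by two steps of random shapes, move one of them around the torus, and close the complementary strip. For the opening and closing to be cheap, the two steps must be regular where they come closest. We establish this first.

\subsection{Near-minima of a step}
For a step $T$, let $\rho_T(x)$ be the total excess of its kinks within distance $L$ of $x$. Let $\mathcal R$ be the event that
\begin{itemize}
\item $\rho_T(x)\le5L/\beta$ for all $x$, and
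\item each interval of length $2\ell+1$ meets kinks of total excess at most $Ce^{-\beta}\ell$.
\end{itemize}
Summing over the families $\xi$ of kinks within distance $L$ of $x$, we have
\begin{equation}\label{e_xi}
\sum_\xi\prod_{\gamma\in\xi}\bar w(\gamma)e^{\beta e(\gamma)/2}\le\exp(Ce^{-\beta/2}L)\le N^{1/\beta}.
\end{equation}
Apply \eqref{e_Pei} with $g=\beta e/2$ for the first condition and $g=e$ for the second. A union bound gives $\mathsf P[\mathcal R]=1-o(1)$, for a suitable constant in the definition of $\mathcal R$.

\begin{lem}\label{l_min}
For every $A$ there is $A'$, independent of $\beta$, with the following property. Let $\varphi:\T_N\to\mathbb R$, and let $\mathcal M$ be the set where $y_T+\varphi$ is within $AL/\beta$ of its minimum. Then
\[
\mathsf E\Big[\one_{\mathcal R}\sum_{x\in\mathcal M}e^{\beta\rho_T(x)/2}\Big]\le N^{A'/\beta}.
\]
The same holds for the maximum.
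\end{lem}

\begin{proof}
Let $\eta\in\mathcal R$ and $x\in\mathcal M$. Delete the family $\xi$ of kinks within distance $L$ of $x$. Then insert $m_1=\lceil(A+6)L/\beta\rceil$ unit kinks with $\Delta=-1$ in $[x-\ell,x-\ell/2]$, and $m_2=m_1+\sum_\xi\Delta$ unit kinks with $\Delta=1$ in $[x+\ell/2,x+\ell]$. The result $\eta'$ is a step.

Each of the two intervals has at least $c\ell$ disjoint free places for a unit kink. So there are at least $\prod_i(c\ell/m_i)^{m_i}$ outcomes. By Lemma \ref{l_gas}(2), each of them satisfies
\[
\mathsf w(\eta)\le\mathsf w(\eta')\,(Ce^{\beta})^{m_1+m_2}\prod_{\gamma\in\xi}\bar w(\gamma).
\]

The position is unchanged outside $[x-\ell,x+\ell]$, and at $x$ it drops by more than $AL/\beta$. Hence every minimizer for $\eta'$ lies within distance $\ell$ of $x$. Given $\eta'$, there are therefore at most $2\ell+1$ choices of $x$. Given also $x$ and $\xi$, the inserted kinks can be identified in at most $\prod_i(Ce^{-\beta}\ell/m_i)^{m_i}$ ways, by the definition of $\mathcal R$.

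The powers of $e^\beta$ and of $\ell/m_i$ cancel. By \eqref{e_xi}, the expectation is at most $(2\ell+1)C^{3m_1}N^{1/\beta}$, as required. For the maximum, reverse the signs.
\end{proof}

\subsection{Good pairs of steps}
Let $T_2$ have law $\mathsf P$. Let $T_1$ be the reflection in $y$ of an independent step with law $\mathsf P$, so that $T_1$ rises and $T_2$ falls as $y$ increases. Let $y_1$ and $y_2$ be their positions, normalized to vanish at $x=0$. Put $g=y_2-y_1$ and $\rho=\rho_{T_1}+\rho_{T_2}$.

Fix a large constant $A$. Let $\mathcal M$ be the set where $g$ is within $AL/\beta$ of its minimum or its maximum. Apply Lemma \ref{l_min} to each step conditionally on the other, and use Markov's inequality. We find a constant $A_1$ such that, with probability at least $1/2$,
\begin{equation}\label{e_good}
\max\rho\le\frac{10L}\beta,\qquad|\mathcal M|\le N^{A_1/\beta},\qquad\max_{\mathcal M}\rho\le\frac{A_1L}{\beta^2},
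\end{equation}
and no kink of $T_2$ has $0$ in its support. We call such a pair \emph{good}. For a good pair, $g$ has oscillation at most $CN/\beta$.

Put $h_0=\lceil A_2L/\beta^2\rceil$, where the constant $A_2$ is large in terms of $A_1$. Let $y_0\in\T_N$ and
\[
j_-:=h_0-\min g\le j\le j_+:=N-h_0-\max g .
\]
Place $T_1$ on the torus at position $y_0+y_1$, and $T_2$ at position $y_0+j+y_2$. In the rows within distance $L/2$ of $x$, each support stays within $C(1+\rho(x))$ of its position at $x$. So a point of $[T_1]$ in row $x$ is at distance at least $h_0/2$ from $[T_2]$ if $x\in\mathcal M$, and at least $AL/(2\beta)$ otherwise.

We may thus glue the two steps into a terrace $T(k,j)$ that has height $k+1$ on the strip from $T_1$ to $T_2$, and height $k$ on the other strip. Each row has mass at most $CL$. By \eqref{e_Psi}, the rectangles meeting both supports contribute at most
\[
CL^2\big(N^{A_1/\beta}e^{-c\beta h_0}+Ne^{-cAL}\big)=o(1).
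\]
Therefore
\begin{equation}\label{e_fact}
\W(T(k,j))\asymp\W(T_1)\W(T_2).
\end{equation}
The same argument applies when $T_2$ is replaced by any of the partly shifted versions constructed next.

\subsection{Adding the layers}
Choose a good pair from the conditioned law, and choose $y_0$ uniformly. The triple $(T_1,T_2,y_0)$ has probability at most
\begin{equation}\label{e_prob}
2\,\W(T_1)\W(T_2)/(N\mathsf Z^2).
\end{equation}

\begin{lem}\label{l_paths}
To each triple one can assign a path of sheets from $\mathsf f_{k_0}$ to $\mathsf f_{N-k_0}$, and to each of its updates $T\to T'$ an integer $m\ge1$ and a real number $\epsilon$, such that the following hold.
\begin{enumerate}
\item We have $\W(T)\gtrsim\W(T_1)\W(T_2)e^{-\beta\epsilon-Cm}$. The number $n$ in \eqref{e_av2} is at most $Cm$.
\item Given $m$, the updated column, and either $\check T$ or $\check T'$, there are at most $C^m$ possibilities for the triple and the update.
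\item For any fixed $C_2$ and all large $\beta$, the expected sum of $e^{\beta\epsilon+C_2m}$ over the updates is $\lesssim N^3$.
\end{enumerate}
\end{lem}

\begin{proof}
For each $k\in[k_0,N-k_0)$, the path passes through
\[
\mathsf f_k,\quad T(k,j_-),\quad T(k,j_-+1),\quad\dots,\quad T(k,j_+),\quad\mathsf f_{k+1}.
\]
The terraces of all sheets in this portion will have mean height within $2$ of $k$. For (2) we may therefore treat $k$ as known.

\smallskip\noindent\textbf{Moving a step.}
To go from $T(k,j)$ to $T(k,j+1)$, shift the lines of $T_2$ parallel to the $y$-axis in lexicographic order of $(x,z)$, starting at $x=0$. Suppose that the current line lies in slice $x$. Let $\gamma$ be the kink of $T_2$ whose support contains $x$, and let $e_x$ be its excess, with $e_x=0$ if there is no such kink. Set
\[
m=1+e_x,\qquad\epsilon=\tfrac67e_x .
\]
Slice $x$ takes at most $m$ updates.

All front lines lie in the slices $x-1$, $x$ and $x+1$. Apart from one change per slice at the level of the step, they have at most $e_x$ changes in total. The seam at $x=0$ costs a bounded amount, since the step is straight there. By Lemma \ref{l_shift}, the energy exceeds that of $T(k,j)$ by at most $\frac67e_x+C$.

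In the rows $x-1$ and $x$, the sum of $n$ over both rows grows by at most a constant factor. So the new halos stay within a bounded distance of $Z=[\gamma]\cup\{0,x\}$, and $\Theta_J$ is unchanged unless $J$ is within a bounded distance of $Z$. The set $Z$ is disjoint from the supports of all other kinks. By \eqref{e_halo}, the sum of the $\Theta_J$ changes by at most $Cm$. Together with \eqref{e_fact}, this proves (1).

All other kinks remain attached to the straight rows in their supports. Thus whatever is erased in passing from $T$ to $\check T$ consists of cubes of the partly shifted kink $\gamma$. Given the updated column, there are at most $C^m$ choices for $\gamma$, for the stage of the shift, and for the erased part. From these data and $\check T$ we recover $T$. Undoing the shift gives $T(k,j)$, and hence the triple. The same applies to $T'$, and (2) follows.

By Lemma \ref{l_step}, $\mathsf E[(1+e_x)e^{(\frac67\beta+C_2)e_x}]\le2$. There are at most $N$ values of each of $k$, $j$ and $x$. So these updates satisfy (3).

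\smallskip\noindent\textbf{Closing a strip.}
We describe a path from $T(k,j_-)$ to $\mathsf f_k$, which is to be followed backwards. The path from $T(k,j_+)$ to $\mathsf f_{k+1}$ is built in the same way, from a maximizer of $g$.

Let $x_*$ be the first minimizer of $g$. The strip has width $h_0$ at $x_*$. For $r=0,\dots,N-1$, overwrite slice $x_*+r$ with that of $\mathsf f_k$, one site at a time in a fixed order. During stage $r$, set
\[
m=r+\lceil L/\beta\rceil,\qquad\epsilon=-2r .
\]

Let $E_r$ be the total excess of the kinks that meet $[x_*-1,x_*+r+1]$. Use the last bound in \eqref{e_good} when $r+1\le L$, and the first bound otherwise. This gives
\[
D_r:=h_0+E_r\le CL/\beta^2+Cr/\beta\le Cm/\beta .
\]
Each slice in that interval differs from the flat slice at no more than $CD_r$ sites, and each erased slice had excess at least $2$. Hence
\[
e(T)\le e(T(k,j_-))-2r+Cm/\beta .
\]
In both sheets, any $s$ consecutive rows have mass at most $C(s+m)$. The two sheets and their supports agree outside $Cm$ consecutive rows. By \eqref{e_Psi}, the sum of the $\Psi_R$ changes by at most $Cm$, and (1) follows.

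For (2), suppose first that $r\le N/2$. Specify $r$, the stage within the slice, and the kinks counted in $E_r$. There are at most $C^m$ choices. Since the width at $x_*$ is $h_0$, these data and the updated column determine $T(k,j_-)$ on the slices concerned. Whatever is erased in passing to $\check T$ consists of cubes of these kinks and of the two cuts, which leaves at most $C^m$ further choices. We then recover $T$ and the triple. If $r>N/2$, we specify the whole triple, which can be done in $C^N\le C^{2m}$ ways.

Stage $r$ has at most $Cm$ updates. So these updates contribute to (3) at most
\[
2N\sum_{r\ge0}Cm\,e^{-2\beta r+C_2m}\le N^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p_layers}]
Average over the triple and apply Cauchy--Schwarz. The left-hand side is at most
\[
E\Big[\sum e^{\beta\epsilon+C_2m}\Big]\cdot E\Big[\sum e^{-\beta\epsilon-C_2m}(\tilde F(T)-\tilde F(T'))^2\Big],
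\]
where the sums run over the updates of the path. The first factor is $\lesssim N^3$. Take $C_2$ large, and use \eqref{e_av2}, \eqref{e_prob} and parts (1) and (2) of Lemma \ref{l_paths}. The second factor is then
\[
\lesssim\frac{e^{\alpha_2N^2}}{N\mathsf Z^2}\sum G_2\lesssim e^{\alpha_2N^2+2\alpha_1N}\sum G_1,
\]
where the last bound uses Lemma \ref{l_step}.
\end{proof}

\subsection{Proof of Proposition \ref{p_flow}}
Let $I_0$ be a vertically reflected sheet, with $a$ below and $b$ above. We take its terrace to be flat at a uniformly chosen height in $\T_N$, and we sample its walls from the gas of Lemma \ref{l_wall}. Its law is
\[
p(I_0)\asymp N^{-1}e^{\alpha_2N^2}W(I_0).
\]
Measure heights from the terrace of $I_0$. For a sheet $I$ as in Proposition \ref{p_layers}, let $I_0\sqcup I\in\mathcal X$ be the configuration obtained by stacking the two sheets. By \eqref{e_W}, $W(I_0\sqcup I)=(1+o(1))W(I_0)W(I)$.

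Proposition \ref{p_av1} therefore gives \eqref{e_hyp} with
\[
F(I)=\bar f(I_0\sqcup I),\qquad G_1(I,v)=2G(I_0\sqcup I,v)/W(I_0).
\]
The configuration $I_0\sqcup I$ determines $I_0$ and $I$. Averaging Proposition \ref{p_layers} over $I_0$, we obtain
\begin{equation}\label{e_bulk}
\big(E\tilde F(\mathsf f_{k_0})-E\tilde F(\mathsf f_{N-k_0})\big)^2\lesssim N^2e^{\Gamma_N}\sum G\lesssim\theta_N\D(f).
\end{equation}

It remains to compare $E\tilde F(\mathsf f_{k_0})$ with $\bar f(a)$. The former is the mean of $\bar f(S)$ for a random slab $S$ whose law is $\lesssim e^{2\alpha_2N^2}W(S)$. All sites of $S$ of color other than $a$ lie in $2\ell^8$ consecutive floors. For $r=1,\dots,N$, paint the columns over $[1,r]^2$ with $a$, one site at a time.

Let $S'$ be a configuration between stages $r$ and $r+1$, where $0\le r<N$. Let $m\ge2r^2$ be the number of bichromatic edges of $S$ over $[1,r]^2$. By \eqref{e_W},
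\[
W(S')\ge W(S)\exp\big((\beta-1)m-C\beta\ell^8(r+1)\big).
\]
The skeleton $\hat S'$ agrees with $S$ at distance more than $2\ell$ from the square. Both contours of $S$ leave the square. Hence, given $\hat S'$, $r$, $m$ and the location of the slab, there are at most $C^{m+\ell^{10}(r+1)}$ choices of $S$.

Cauchy--Schwarz along the path and \eqref{e_av1} give
\[
\big(E\bar f(S)-\bar f(a)\big)^2\lesssim N^Ce^{2\alpha_2N^2}\sum_{r\ge0}e^{-r^2+C\beta\ell^{10}(r+1)}\sum G\le e^{2\alpha_2N^2+\ell^{21}}\D(f).
\]
This is smaller than $\theta_N\D(f)$. Painting with $b$ compares $E\tilde F(\mathsf f_{N-k_0})$ with $\bar f(b)$ in the same way. Together with \eqref{e_bulk} and Lemma \ref{l_cont}, this proves the proposition.\qed

\section{Gateway Configurations}\label{s_gate}

Fix the color $a$. We also fix a small constant $\delta>0$, which is chosen before $\beta$. The symbol $\delta'$ denotes quantities that tend to zero with $\delta$.

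\subsection{Gateway configurations}
Let $V(S)$ be the number of sites at which $S\ne a$. A skeleton $S$ is \emph{split} if it has exactly two contours and, after a permutation of the coordinates, they are separated by two monochromatic slabs. Each slab must have more than $2\ell$ floors, and their colors must be $a$ and some $b\ne a$.

Cutting along the slabs gives two connected sheets $I$ and $I'$, where we reflect the one that has $a$ below. We have $W(S)=(1+o(1))W(I)W(I')$. For a small wall, put $v(\gamma)=\sum_uh_\gamma(u)$, so that
\[
|v(\gamma)|\le\min\{Ce(\gamma)^3,\ell^7\}.
\]
Let $v(S)$ be the sum of $v(\gamma)$ over the small walls of both sheets. Then $V(S)-v(S)$ is the volume between the two terraces.

\begin{defn}[Gateway configurations]\label{d_gate}
A configuration $\sigma$ belongs to $\mathcal G$ if $\hat\sigma$ is split, $|v(\hat\sigma)|\le\delta N^2$, and the two terraces have the following form. One is flat. The other consists of a rising and a falling step, whose supports lie in parallel strips at distance at least $N/4$ from each other.
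\end{defn}

Let $\mathbf Q$ be the law of the following experiment. Choose uniformly the orientation, the color $b$, the sheet carrying the steps, the two heights and the two step positions. Then sample two independent steps from $\mathsf P$, then the small walls, and then the small contours. By \eqref{e_muW} and Lemmas \ref{l_wall} and \ref{l_step},
\begin{equation}\label{e_Q}
\mu(\sigma)\lesssim N^4e^{-2\alpha_2N^2}\mathsf Z^2\,\mathbf Q(\sigma)\lesssim N^3e^{-\Gamma_N}\mathbf Q(\sigma)\qquad\text{for }\sigma\in\mathcal G .
\end{equation}

The volumes at which about half of the torus and about half of a layer are filled form the set
\[
\mathcal K_s=\big\{V\in\mathbb R:|V/N^3-\tfrac12|\le s,\ d(V/N^2,\tfrac12+\Z)\le s\big\}.
\]

\begin{prop}\label{p_gate}
We have $\mu[V(\hat\sigma)\in\mathcal K_{5\delta},\ \sigma\notin\mathcal G]\le e^{-\Gamma_N-\ell}$.
\end{prop}

\subsection{An isoperimetric lemma}

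\begin{lem}\label{l_iso}
Let $d\in\{2,3\}$ and $h_1,h_2:\T_N^d\to\Z$. Suppose that their total variations sum to at most $(2+\delta)N^{d-1}$, and that the mean of $h_1+h_2$ is within $7\delta$ of $\frac12+\Z$. Then, up to an additive integer and a lattice symmetry, one of the two functions is within $\delta'N^d$ in $\ell^1$ of the indicator of $\{0\le x_d<N/2\}$.
\end{lem}

\begin{proof}
By compactness in $BV$, it suffices to treat integer-valued functions on the continuous unit torus with $\delta=0$. Let $E$ run over the level sets $\{h_i\ge j\}$, and let $m_E$ be their measures. The condition on the mean gives $\sum_E\min\{m_E,1-m_E\}\ge\frac12$.

A non-constant indicator on a circle has variance at most $\frac14$ and variation at least $2$. The Efron--Stein inequality and the coarea formula therefore give
\[
\tfrac14\le\tfrac12\sum_E\min\{m_E,1-m_E\}\le\sum_Em_E(1-m_E)\le\sum_E\sum_{i=1}^d\int\mathrm{Var}_{x_i}(\one_E)\le\tfrac14 .
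\]
So exactly one level set is non-trivial, and it has measure $\frac12$. Equality in the Efron--Stein inequality makes its indicator a sum of functions of one variable each. Since it takes only two values, it depends on one variable. Its variation is $2$, so the set is a slab.
\end{proof}

\subsection{Proof of Proposition \ref{p_gate}}
By \eqref{e_muW}, we may bound total weights $\sum W(S)$ of skeletons.

\smallskip\noindent\textbf{Step 1: a priori bounds for split skeletons.}
Each wall of a connected terrace has excess at least $c\ell$. Counting as in Lemma \ref{l_cont}, the connected terraces of excess $k$ have total $\W$-weight at most $e^{-(\beta-C)k}$, up to vertical translation. By Lemma \ref{l_wall},
\begin{equation}\label{e_split}
\sum_{S\text{ split}}W(S)\lesssim N^2e^{-2\alpha_2N^2},
\end{equation}
and the split skeletons with $e(\check I)+e(\check I')>(2+\delta)N$ have weight at most $e^{-\Gamma_N-N}$.

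Given the terraces, apply \eqref{e_Pei} with $g=\ell^{-7}|v|$. It shows that $|v(S)|>\delta N^2$ has conditional probability at most $e^{-\delta N^2/(2\ell^7)}$. These skeletons also have weight at most $e^{-\Gamma_N-N}$.

\smallskip\noindent\textbf{Step 2: split skeletons with $V(S)\in\mathcal K_{6\delta}$.}
Exclude the two classes just estimated. Lemma \ref{l_iso} then applies to the heights of $\check I$ and $\check I'$. We may assume that the height of $T=\check I$ is close to the indicator of $\{0\le y<N/2\}$.

All but $\delta'N$ slices of $T$ have non-constant height, and each of these has excess at least $2$. This accounts for all but $\delta'N$ of the available excess. So all but $\delta'N$ rows are \emph{plain}: they consist of two identical slices with simple columns and exactly two unit jumps, located within $\delta'N$ of $y=0$ and of $y=N/2$. The other rows of $T$, together with all of $\check I'$, have mass at most $\delta'N$.

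A wall containing a jump of a plain row therefore stays within $\delta'N$ of one of the two lines. The height increments of this wall sum to $\pm1$ along that slice, hence along every slice. So the wall contains the corresponding jump of every plain row. There are thus exactly two such walls, and they are steps as in Definition \ref{d_gate}.

Every other wall $\gamma$ of $\check I$ or $\check I'$ has diameter between $\ell$ and $\delta'N$, so it can be split off. Doing so affects only the rectangles $R$ that meet $[\gamma]$. No halo of another wall contains such a rectangle, so the other walls give it mass at most $C(1+\diam R)^4$. By \eqref{e_Psi}, splitting off $\gamma$ multiplies $\W$ by at least $e^{(\beta-C)e(\gamma)}$.

The sum of $\prod e^{-(\beta-C)e(\gamma)}$ over non-empty families of such walls is at most $e^{-3\ell}$. Comparing with the count in \eqref{e_Q}, we conclude that the split skeletons with $V(S)\in\mathcal K_{6\delta}$ have weight
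\begin{equation}\label{e_window}
\lesssim N^3e^{-\Gamma_N},
\end{equation}
and that those which are not gateway skeletons have weight at most $e^{-\Gamma_N-2\ell}$.

\smallskip\noindent\textbf{Step 3: skeletons that are not split.}
Let $V(S)\in\mathcal K_{5\delta}$. By Lemma \ref{l_cont}, we may assume that $H(S)\le(2+\delta)N^2$. We shall map $S$ to a split skeleton by cutting the tubes that may join its two interfaces.

By Lemma \ref{l_iso}, we may assume that $\{S\ne a\}$ is close to $\{0\le z<N/2\}$. As in Step 2, all but $\delta'N^2$ vertical lines then have exactly two changes, within $\delta'N$ of $0$ and of $N/2$. If $p(z)$ is the number of bichromatic edges inside floor $z$, then $\sum_zp(z)\le\delta'N^2$.

A set of $s\le N^2/2$ sites in a floor has at least $\sqrt s$ boundary edges. Some floor near $z=N/4$ has $p(z)\le\delta'N$, and so is almost monochromatic, with a color $b\ne a$. It follows that $b$ occupies more than half of every floor within distance $N/6$ of $N/4$. The color $a$ does the same near $3N/4$.

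We work at $z_0=\lfloor N/4\rfloor$; the construction near $3N/4$ is identical. Put
\[
P(k)=\sum_{|z-z_0|\le k}p(z),\qquad d_k=P(k+1)-P(k).
\]
If $P(\lfloor N/16\rfloor)\le\sqrt N$, there is already a monochromatic slab of more than $2\ell$ floors, and we do nothing. Otherwise there is $k\in[N/16,N/8]$ with $d_k^2\le P(k)/3$. Indeed, if there were none, then $\sqrt P$ would grow by at least $1/5$ at each step, contradicting $P\le\delta'N^2$.

Paint the floors $|z-z_0|\le k$ with $b$, and let $D_1$ be the function subtracted from $S$ in doing so. Call the sites of color other than $b$ in the two adjacent floors \emph{roots}. There are $s\le d_k^2\le P(k)/3$ roots. Let $E\ge P(k)$ count the bichromatic edges of $S$ that touch the painted floors. The energy drops by $E-s$, while
\[
\sqrt N\le P(k)\le H(D_1)\le E+s\le2(E-s).
\]

Let $D_2$ be the corresponding function near $3N/4$. The painted configuration consists of two sheets of total excess at most $\delta N^2$, so each has a flat block. Subtract their floating contours, whose sum we denote by $D_3$. The result $S^*=S-D_1-D_2-D_3$ is a split skeleton. With $m=\sum_iH(D_i)$, we have $H(S)-H(S^*)\ge m/2$, and hence
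\[
W(S)\le W(S^*)e^{-\beta m/2+Cm}.
\]
Since $S$ is not split, we have either painted or removed a contour of $S$. Thus $m\ge\ell/4$.

We claim that there are at most $C^m$ choices of $(D_1,D_2,D_3)$. If painting took place, then $m\ge\sqrt N$, and the roots are determined by their floors and by at most $C\sqrt m$ boundary edges. They can be chosen in $N^{C\sqrt m}\le C^m$ ways, and there are at most $m$ of them. Each contour of each $D_i$ either has a cube containing a root, or is a contour of $S$ and so has diameter greater than $\ell$. The claim follows as in Lemma \ref{l_cont}.

By \eqref{e_split}, the skeletons with $m\ge5N$ have weight at most $e^{-\Gamma_N-N}$. Suppose that $m<5N$. Each $D_i$ vanishes on a whole floor, so by the isoperimetric inequality it is non-zero on at most $CN^{3/2}$ sites. Hence $V(S^*)\in\mathcal K_{6\delta}$. By \eqref{e_window}, these skeletons have weight
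\[
\lesssim N^3e^{-\Gamma_N}\sum_{m\ge\ell/4}e^{-\beta m/2+Cm}\le e^{-\Gamma_N-2\ell}.
\]
Adding the bounds of the three steps proves the proposition.\qed

\section{Construction of Test Function}\label{s_test}

The test function will depend on the volume between the two terraces. Define
\[
V^*(\sigma)=\begin{cases}V(\hat\sigma)-v(\hat\sigma)&\text{if }\sigma\in\mathcal G,\\ V(\hat\sigma)&\text{otherwise.}\end{cases}
\]
On $\mathcal G$, only updates near the two steps can change $V^*$. The next lemma makes this quantitative.

\begin{lem}\label{l_grad}
We have
\[
\sum_{\sigma,\sigma'\in\mathcal G:\,\sigma\sim\sigma'}\min\{\mu(\sigma),\mu(\sigma')\}\,(V^*(\sigma)-V^*(\sigma'))^2\lesssim N^4e^{-\Gamma_N}.
\]
\end{lem}

\begin{proof}
By an \emph{excitation} of $\sigma$ we mean a small contour, a small wall or a kink. Its size is $H(\gamma)$ for a contour and $e(\gamma)$ otherwise. Its distance from a site $v$ is measured after projecting $v$ on the plane for a wall, and on the axis of the steps for a kink.

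Fix a large constant $A$. Let $r(\sigma,v)$ be the largest size of an excitation whose distance from $v$ is at most $A$ times its size, with $r(\sigma,v)=1$ if there is none. Let $\sigma,\sigma'\in\mathcal G$ differ at $v$. By symmetry, we may assume that $r:=r(\sigma,v)\ge r(\sigma',v)$. In both configurations, every excitation within distance $Ar$ of $v$ has size at most $r$.

A small contour that is not common to $\sigma$ and $\sigma'$ has a cube at $v$. So the two skeletons agree at distance more than $6r$ from $v$. In both of them, $n\le Cr$ on the blocks within distance $8r$ of $v$. Hence every wall at distance more than $Cr$ from $v$ is common to both, where $C$ does not depend on $A$. We take $A$ large compared with this constant. At most $Cr^2$ small walls are then not common, and
\[
|V^*(\sigma)-V^*(\sigma')|\le Cr^5 .
\]

Suppose that this difference is not zero. Then the skeletons differ, which forces $\partial\hat\sigma$ to come within distance $8r$ of $v$. The terraces differ as well, which forces the support of a step of $\sigma$ to come within distance $Ar$ of the projection of $v$. We call $v$ \emph{$r$-active} for $\sigma$ if $r(\sigma,v)=r$ and these two conditions hold.

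Fix the coordinate of $v$ along the steps. If $v$ is $r$-active, then the steps leave at most $Cr^3$ possibilities for its column. Given the column, the skeleton leaves at most $Cr^4$ possibilities for $v$. Unless $r=1$, there is also an excitation of size $r$ within distance $Ar$ of $v$. We bound the probability of this by \eqref{e_Pei}. For a kink we apply it directly, for a wall conditionally on the steps, and for a contour conditionally on the skeleton.

It follows that the $\mathbf Q$-expected number of $r$-active sites is at most $CNr^Ce^{-r}$. Multiply by $r^{10}$, sum over $r$, and use \eqref{e_Q}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p_test}]
Let $\chi:\mathbb R\to[0,1]$ decrease from $1$ to $0$, with a constant slope on $\mathcal K_\delta$ and zero slope elsewhere. Then $|\chi'|\le CN^{-3}$. Put $f=\chi(V^*)$.

If $\sigma\sim\sigma'$, then $|V(\hat\sigma)-V(\hat\sigma')|\le C\ell^3$. Also $|V^*(\sigma)-V(\hat\sigma)|\le\delta N^2$ always. Thus $f(\sigma)\ne f(\sigma')$ implies that both $V(\hat\sigma)$ and $V(\hat\sigma')$ lie in $\mathcal K_{5\delta}$. Lemma \ref{l_grad} and Proposition \ref{p_gate} give
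\[
\D(f)\lesssim N^{-6}\cdot N^4e^{-\Gamma_N}+N^3e^{-\Gamma_N-\ell}\lesssim\theta_N^{-1}.
\]

Let $\mathcal B$ be the set of configurations that differ from their skeleton at more than $N^3/10$ sites. By \eqref{e_conc}, $\mu(\mathcal B)\le e^{-cN^3/\ell^3}$. We have $f=1$ on $\V_a\setminus\mathcal B$ and $f=0$ on $\breve\V_a\setminus\mathcal B$. Correcting $f$ on $\mathcal B$ changes $\D(f)$ by $o(\theta_N^{-1})$ and gives $f_a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_path}]
Let $\mathcal B'$ be the union of $\mathcal B$ and the set in Proposition \ref{p_gate}. The total jump rate is at most $qN^3$, and $\mu_a\le2q\mu$. By stationarity, the probability of visiting $\mathcal B'$ before time $N\theta_N$ is at most
\[
2q\,\mu(\mathcal B')(1+qN^4\theta_N)=o(1).
\]
By Theorem \ref{t_EK}, $\tau_a\le N\theta_N$ with probability $1-o(1)$.

Along a transition that avoids $\mathcal B$, the volume $V(\hat\sigma(t))$ goes from below $0.45N^3$ to above $0.55N^3$, with jumps of at most $C\ell^3$. It therefore enters $\mathcal K_\delta$. If the transition also avoids $\mathcal B'$, the configuration at that moment belongs to $\mathcal G$.
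\end{proof}

\end{document}
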